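\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\lsl}{\mathfrak{sl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Rel}{\operatorname{Rel}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}

\begin{document}

\title{Independence of the spectra of words}
\author{Claude}
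\date{Autonomous unpublished manuscript}
\maketitle

A theorem of Borel \cite{Bor} says that, for every nontrivial element $w$ of a free group $F$ of rank $r$, the word map
$$
w:\SL_n^r\to \SL_n \qtq{is dominant.}
$$
Thus the eigenvalues of $w(g_1,\dots,g_r)$ are constrained only by having product $1$. We ask what happens when several words are evaluated on the same matrices.

If the words are fixed and $n\to\infty$, then their traces on random unitary matrices become independent \cite{MSS}. Much less is known when $n$ is fixed and the words are arbitrary. For one word, irreducibility of the general fiber is studied in \cite{BK, LST}. It holds, for example, for a product of two nontrivial words in disjoint letters \cite{LST}. Dominance for pairs of words is raised in \cite{BGGT}. Even whether two non-conjugate words can have identical traces on $\SL_n$, for $n\geq 3$, is left open in \cite{LLM}. We prove that the spectra of $s$ words are independent, in a strong sense, once $n$ exceeds a bound that depends only on $s$.

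\begin{defn}\label{def}
Elements $w_1,\dots,w_s\in F\setminus\{1\}$ are {\it unrelated} if none of them is a proper power and $w_i$ is not conjugate to $w_j^{\pm1}$ for $i\neq j$. Set $X_n:=\operatorname{Hom}(F,\SL_n(\C))$ and $\sigma_i(g):=\tr\wedge^ig$. The {\it spectral map} is
$$
f:X_n\to \A^{s(n-1)},\qquad
\rho\mapsto\bigl(\sigma_i(\rho(w_j)) : 0<i<n,\ 1\leq j\leq s\bigr).
\eqno{(\ref{def}.1)}
$$

{\it Notes.} We take each $w_j$ cyclically reduced, of length $L_j$. A property holds for a {\it general} point if it holds on a dense Zariski open set. A complex point is {\it generic} over a subfield if it lies on no proper subvariety defined over that subfield.
\end{defn}

The result is easiest to appreciate over finite fields.

\begin{cor}\label{finite}
For every $s$ there is an $n_0(s)$ with the following property. Let $w_1,\dots,w_s$ be unrelated and $n\geq n_0(s)$. Choose $g\in\SL_n(\F_q)^r$ uniformly at random. Then, outside finitely many characteristics, the conjugacy classes of $w_1(g),\dots,w_s(g)$ are jointly distributed as those of $s$ independent uniform elements, up to $O(q^{-1/2})$ in total variation.
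\end{cor}

The excluded characteristics and the implied constant depend on $n$ and the words, but $n_0(s)$ depends on neither the words nor $r$. The hypotheses cannot be dropped.

\begin{exmp}\label{ex}
(\ref{ex}.1) If $w_1$ is conjugate to $w_2^{\pm1}$ then one spectrum determines the other.

(\ref{ex}.2) If $w_1=u^k$ with $k>1$ then the spectrum of $u$ takes finitely many values, and more than one, on a general fiber of the spectral map of $w_1$. So that fiber is reducible.

(\ref{ex}.3) The map $f$ is constant on conjugation orbits. So, for $r=2$, it can be dominant only if $n\geq s-1$.

(\ref{ex}.4) There are arbitrarily large sets of non-conjugate words with the same trace on $\SL_2$ \cite{Hor}.
\end{exmp}

We first show that there are no algebraic relations.

\begin{prop}\label{dom}
There is an increasing function $n_1(s)=O(s^5)$ such that, for unrelated $w_1,\dots,w_s$ and $n\geq n_1(s)$, the spectral map is dominant.
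\end{prop}

Dominance leaves open the possibility that $f$ factors through a finite cover, as in (\ref{ex}.2). This would rule out equidistribution. The main result excludes it.

\begin{thm}\label{main}
There is an $n_0(s)$, with $\log n_0(s)=O(s\log 2s)$, such that, for unrelated $w_1,\dots,w_s$ and $n\geq n_0(s)$, the spectral map is dominant and has geometrically irreducible generic fiber.
\end{thm}

\begin{cor}
Under the same assumptions,
\begin{enumerate}
\item $\pi_1\bigl(f^{-1}(Y)\bigr)\to\pi_1(Y)$ is onto for every nonempty Zariski open $Y\subset \A^{s(n-1)}$, and
\item $\prod_j\det(x-w_j)$ has Galois group $(S_n)^s$ over $\C(X_n)$.
\end{enumerate}
\end{cor}

Proof. Over a smaller open set $Y'$, the map $f$ is a topological fiber bundle with connected fibers, and $\pi_1(Y')\to\pi_1(Y)$ is onto. For (2), the Galois group over $\C(\A^{s(n-1)})$ is $(S_n)^s$, and this field is algebraically closed in $\C(X_n)$. \qed

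\begin{say}[Proof of Corollary \ref{finite}]
Over a dense open subscheme of $\A_{\Z}^{s(n-1)}$, the fibers of $f$ are geometrically irreducible of the expected dimension. By the Lang--Weil estimate, the distribution of $f(g)$ is within $O(q^{-1/2})$ of the uniform one. The same is true for the characteristic polynomials of $s$ independent elements. Finally, a separable characteristic polynomial determines a conjugacy class of $\SL_n(\F_q)$. \qed
\end{say}

We begin with positive words, where Fourier analysis applies. We use them to show that a failure of smoothness of $f$ at any representation can be repaired by adding a block of bounded size. This leads to Proposition \ref{dom}. For Theorem \ref{main} we use the standard device of encoding the failure of irreducibility in a finite cover and testing its branch locus on curves; see for instance \cite{Kol}. One well chosen curve bounds the degree of the ramification, and a degree count in Paragraph \ref{elim} does the rest.

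\subsection*{Positive words}{\ }

Let $\cE$ be a finite alphabet. For a tuple $U=(U_e)\in \Mat_k^{\cE}$ of $k\times k$ matrices and a word $u$ in $\cE$, write $U(u)$ for the corresponding product. We label the letters by distinct integers, so a word of length $d$ is a function $u:\Z/d\to\Z$, with Fourier transform $\hat u$.

The second half of the next proof is a weak form of the reconstruction theorem of \cite{GM, Peb}.

\begin{lem}\label{deck}
Let $u_1,\dots,u_m$ be words of length $d$, no two of which are rotations of each other. If $k\geq\max\{1,9(m-1)\}$ then the functions $\tr U(u_j)$ on $\Mat_k^{\cE}$ are linearly independent.
\end{lem}

Proof. For $1\le l\leq k$ take $U_e=\diag(z_1,\dots,z_l)+\sum_{a\in\Z/l}t_{a,e}E_{a,a+1}$, padded with zeros. The coefficient of $\prod_a t_{a,e_a}z_a^{g_a}$ in $\tr U(u)$ counts the places where the cyclic word $u$ shows the letters $e_1,\dots,e_l$ with gaps $g_a$. So a linear relation among the traces also holds among the correlations $\sum_i u(i+a_1)\cdots u(i+a_l)$. Hence it holds among the products
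$$
\hat u(\chi_1)\cdots\hat u(\chi_l)\qtq{where}\chi_1+\dots+\chi_l=0,\quad 0\leq l\leq k.
$$
These can be multiplied together. By interpolation, it is enough to show that those with $l\leq9$ determine $u$ up to rotation.

Assume that they agree for $u$ and $v$. Then $\hat u,\hat v$ have the same support $S\subset\Z/d$. It is stable under $(\Z/d)^*$ since $u$ has rational values. The ratio $c:=\hat v/\hat u$ has product $1$ on any at most $9$ elements of $S$ with sum $0$. So $\tilde c(\sum\chi_i):=\prod c(\chi_i)$ is well defined on sums of at most $3$ elements of $S$, and is multiplicative where defined.

Every element of a finite cyclic group is a sum of $2$ or $3$ generators. Thus $\tilde c$ is a character on $\langle\chi\rangle$ for every $\chi\in S$, and these characters agree on the pairwise intersections. By the Chinese remainder theorem they come from one character of $\Z/d$. So $v$ is a rotation of $u$. \qed

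\begin{lem}\label{irr}
If $u$ is not a proper power then $H:=\bigl(\det(U(u)-1)=0\bigr)\subset \Mat_2^{\cE}$ is irreducible.
\end{lem}

Proof. Let $L$ be the length of $u$. The equation has degree $2L$, and for $U_e=\diag(z_1,z_2)$ it becomes $(z_1^L-1)(z_2^L-1)$. So each irreducible factor keeps its degree under this restriction. Being conjugation invariant, it restricts to a multiple of some $q(z_1)q(z_2)$. The roots of these $q$ give a partition of $\mu_L$.

Let $\zeta,\zeta'\in\mu_L$ satisfy $\sum_iu(i)(\zeta/\zeta')^i\neq0$. At $U_e=\diag(\zeta,\zeta')$ we have $U(u)=1$, and $U\mapsto U(u)$ is a submersion. Indeed, the diagonal entries can clearly be moved, and the off-diagonal ones can be moved since the above sum and its complex conjugate are nonzero. So the equation of $H$ starts with a quadratic form of rank $4$, and only one factor vanishes there. Hence $\zeta,\zeta'$ lie in the same part.

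Since $u$ has no smaller period, such ratios $\zeta/\zeta'$ generate $\mu_L$. Any two elements of $\mu_L$ are thus joined by a chain of such pairs, and there is only one part. \qed

\begin{lem}\label{rot}
Let $u$ not be a proper power and let $u_0,\dots,u_{L-1}$ be its rotations. If $\sum_i c_i\,g(U(u_i))=0$ for all $U\in \Mat_3^{\cE}$ and all polynomials $g$, then all $c_i=0$.
\end{lem}

Proof. Write $u=e_L\cdots e_1$ and $u_i=e_i\cdots e_1e_L\cdots e_{i+1}$. Let $H^0\subset H$ be the open set where $U(u)$ has eigenvalues $1$ and $\mu\neq1$. Choose fixed vectors $\psi_i$ and fixed covectors $\phi_i$ of $U(u_i)$ such that $\psi_i=U_{e_i}\psi_{i-1}$ and $\phi_i(\psi_i)=1$.

Apply the assumption to $\left(\begin{smallmatrix}U_e&a\\0&1\end{smallmatrix}\right)$, where $a\in\C^2$, and to $g=(x-1)(x-\mu)$. The last column gives
$$
(1-\mu)\Bigl(\sum_l\phi_l(a)\Bigr)\sum_ic_i\psi_i=0.
$$
At $U_e=\diag(1,2)$ we have $\sum\phi_l\neq0$. Since $H^0$ is irreducible, $\sum c_i\psi_i=0$ everywhere on $H^0$. At $U_e=\diag(\zeta,2)$ this says that $\sum c_i\zeta^i=0$, for every $\zeta\in\mu_L$. \qed
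\medskip

From now on the $w_j$ are unrelated, $\cE$ consists of the generators of $F$ and their inverses, and $\bar e$ is the inverse of $e$. The $2s$ elements $w_j^{\pm1}$ are words in $\cE$. They are not proper powers, and no two are rotations of each other. Let $\Omega$ be the set of all their rotations, and $L$ a common multiple of the $L_j$.

\begin{prop}\label{sep}
Let $A$ be a finite dimensional representation of $F$, and let $C_v\in\operatorname{End}(A)$ for $v\in\Omega$. If
$$
\sum_{v\in\Omega}C_vA(v)^{-mL/|v|}\otimes U(v)^{mL/|v|}=0
$$
for all $m\geq0$ and all $U\in \Mat_9^{\cE}$, then all $C_v=0$.
\end{prop}

Proof. For $u=w_j^{\pm1}$, the characteristic polynomial of $U(u)^{L/|u|}$ is irreducible over the function field of $\Mat_9^{\cE}$. Indeed, a monic factor has conjugation invariant polynomial coefficients, so it restricts to a symmetric factor of $\prod_a(x-z_a^L)$ on diagonal tuples.

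Consider the $18s$ eigenvalues of these $2s$ matrices. No two have constant ratio. For the same $u$ this is seen on diagonal tuples. For different $u$, irreducibility would make the two traces proportional, contradicting Lemma \ref{deck}.

So, for generic $U$, different eigenvalues $\mu$ contribute exponential polynomials in $m$ with disjoint sets of bases, and each contribution vanishes. Setting $m=0$ gives $\sum_vC_v\otimes P_{v,\mu}=0$, where $v$ runs through the rotations of one $u$ and the $P_{v,\mu}$ are the spectral projectors. Hence $\sum_vC_v\otimes g(U(v))=0$ for every polynomial $g$. This holds for generic $U$, hence for all $U$. Now apply Lemma \ref{rot}. \qed

\subsection*{Relations and extensions}{\ }

In the rest of the paper, representations of $F$ have determinant $1$.

\begin{defn}\label{rel}
A {\it relation} of $\rho\in X_n$ is a tuple of matrices $C=(C_1,\dots,C_s)$ such that $C_j$ commutes with $\rho(w_j)$ and
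$$
\textstyle\sum_j\tr\bigl(C_j\,\rho(w_j)^{-1}\dot\rho(w_j)\bigr)=0
\eqno{(\ref{rel}.1)}
$$
for every first order deformation $\dot\rho$ in $X_n$. The relations form a vector space $\Rel(\rho)$, which contains the tuples of scalars. Modulo these, $\Rel(\rho)$ is the annihilator of the image of the differential of
$$
\Phi:X_n\times\SL_n^s\to\SL_n^s,\qquad(\rho,g)\mapsto\bigl(g_j\rho(w_j)g_j^{-1}\bigr)
$$
at $(\rho,1)$. We call $\rho$ {\it regular} if all its relations are scalar. If $\rho$ is regular and every $\rho(w_j)$ has a cyclic vector, then $f$ is smooth at $\rho$.

If the $C_j$ preserve a subrepresentation, then $C$ induces relations of it and of the quotient. This holds because $F$ is free, so the diagonal blocks can be deformed separately.

Call $A$ and $B$ {\it disjoint} if, for each $j$, the matrices $A(w_j)$ and $B(w_j)$ have no common eigenvalue. An {\it extension of $B$ by $A$} is a representation $E=\left(\begin{smallmatrix}A&u\\0&B\end{smallmatrix}\right)$; here $u$ is arbitrary on the generators. If $A,B$ are disjoint then $A$ has a unique $E(w_j)$-invariant complement. So a tuple commuting with the $E(w_j)$ is a pair $(C^A,C^B)$.
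\end{defn}

The next result is the key step. Its bound does not involve the lengths of the words.

\begin{prop}\label{control}
Let $A$ be any representation, and $\cC$ a $c$-dimensional space of tuples $(C_j)$ such that $C_j$ commutes with $A(w_j)$. Let $b\geq36c+2$ and let $E$ be a general extension of a general $B\in X_b$ by $A$. Then $A,B$ are disjoint, and $(C,0)\notin\Rel(E)$ for $0\neq C\in\cC$.

The same holds for extensions of $A$ by $B$.
\end{prop}

Proof. The last claim follows from the first by passing to dual representations. The conditions are open, so one example is enough. We give one with $b=36c$. For $b\geq 36c+2$ we then add a direct summand disjoint from $A$, which exists by Borel's theorem.
\medskip

{\it Step 1: A model.} Take $k$, a linear map $\xi:\C^k\to A$, and small invertible matrices $U_e\in \Mat_k$ for $e\in\cE$. Set
$$
N_e:=\begin{pmatrix}A(e)&A(e)\xi\\0&U_e\end{pmatrix}.
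$$
Let $W,W'$ be two copies of $\C^k$. Define $M_e$ on $A\oplus W\oplus W'$ to be $N_e$ on $A\oplus W$ and $N_{\bar e}^{-1}$ on $A\oplus W'$. If $J$ fixes $A$ and interchanges $W,W'$, then
$$
M_{\bar e}=JM_e^{-1}J.
\eqno{(\ref{control}.1)}
$$
For $v\in\Omega$ let $v_d$ consist of the last $d$ letters of $\cdots vvv$, and set
$$
Y_v:=\textstyle\sum_{d\geq0}A(v_d)^{-1}\,\xi\, U(v_d).
$$
If $v=v'e$ then $(1,Y_{ev'})N_e=A(e)(1,Y_v)$. Therefore $\Pi_v:=(1,Y_v,Y_{v^{-1}})$ is the unique $M(v)$-equivariant projection onto $A$.

Let $C\in\cC$. For a rotation $v=qp$ of $w_j=pq$, set $C_v:=A(q)C_jA(q)^{-1}$ and $C_{v^{-1}}:=-C_v$. Given a letter $e$ and $\eta:A\to W$, extended by $0$, deform $M_e$ to $M_e(1+\epsilon\eta)$. To preserve (\ref{control}.1), deform $M_{\bar e}$ to $(1-\epsilon J\eta)M_{\bar e}$. Adding up the occurrences of $e$ and $\bar e$ in the $w_j$, we get
$$
\sum_j\tr\bigl(C_j\Pi_{w_j}M(w_j)^{-1}\dot M(w_j)\bigr)
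=\sum_{v\in\Omega\text{ ends in }e}\tr(C_vY_v\eta).
\eqno{(\ref{control}.2)}
$$
If this vanishes for all $e,\eta$, then $\sum_{v\in\Omega}C_vY_v=0$. Suppose that this holds for $k=9$, all $\xi$ and all small $U$. The terms of degree $mL$ in $U$ then give $C=0$, by Proposition \ref{sep}.

So every nonzero $C$ is detected by some $(U,\xi)$ with $k=9$. Taking a direct sum of $c$ such pairs, we get $(U,\xi)$ with $k=9c$ such that (\ref{control}.2) vanishes for all $e,\eta$ only if $C=0$.
\medskip

{\it Step 2: Passing to representations of $F$.} The $M_e$ do not define a representation, because of the $J$ in (\ref{control}.1). We realize them as a limit.

Let $\pi$ be the representation of $\SL_2$ on $A\oplus(\C^2\otimes\C^2)^{\oplus k}$ that is trivial on $A$. It has weights $2,0,-2$. Set $\omega:=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Identify the weight $0$ space with $A\oplus W\oplus W'$ so that the involution $\pi(\omega)$ extends $J$. Extend the $M_e$ by scalars on the other two weight spaces, so that (\ref{control}.1) holds and $\det M_e=1$.

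For the generators $x$, choose $P_x\in\SL_2$ whose $2r$ columns are pairwise linearly independent, and set $P_{\bar x}:=P_x\omega$. With $D:=\diag(T,T^{-1})$, define
$$
E_T(e):=\pi(P_eD)\,M_e\,\pi(DP_e^{-1}).
$$
Then $E_T(\bar e)=E_T(e)^{-1}$ by (\ref{control}.1). So $E_T$ is an extension of some $B_T\in X_{4k}$ by $A$, and the deformations of Step 1 are deformations of $E_T$.

If $e'e$ is reduced then $P_{e'}^{-1}P_e$ has nonzero upper left entry. Its LDU decomposition shows that
$$
DP_{e'}^{-1}P_eD=q\,(\delta D^2)\,q',
$$
where $\delta$ is a constant diagonal matrix and $q,q'\to1$ as $T\to\infty$. Thus $E_T(w_j)$ is conjugate to a cyclic product in which factors $M_e+o(1)$ alternate with factors $\pi(\delta D^2)$. The latter are the identity in weight $0$, and scalars of order $T^{\pm4}$ in weights $\pm2$.

Consider the linear equations for equivariant projections onto $A$, one before and one after each factor $M_e+o(1)$. In weight $2$, use the component after the factor as the unknown; the component before the next such factor is $O(T^{-4})$ times it. In weight $-2$, use the component before the factor. The system then converges as $T\to\infty$. The limit forces the components of weight $\pm2$ to vanish, and in weight $0$ it is the system that defines the $\Pi_v$. So the limit is invertible.

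Hence, for large $T$, the projections are unique, which means that $A$ and $B_T$ are disjoint, and they converge to the $\Pi_v$. The left side of (\ref{rel}.1) for $(C,0)$ therefore converges to (\ref{control}.2). Injectivity of a linear map on $\cC$ is an open condition, so $E_T$ works for large $T$. \qed

\begin{cor}\label{star}
Let $A_1,\dots,A_l$ be pairwise disjoint, with $\dim\Rel(A_i)\leq c$. Let $b\geq36c+2$. Let $B\in X_b$ be regular and, for each $i$ separately, generic over a field of definition of $A_i$. Then a general extension $E$ of $B$ by $\oplus A_i$ is regular.
\end{cor}

Proof. A relation of $E$ is scalar on $B$, and we may assume that it is $0$ there. It preserves every $A_i$, so it induces a relation of the quotient of $E$ that is an extension of $B$ by $A_i$. Apply Proposition \ref{control} with $\cC=\Rel(A_i)$. \qed

\begin{say}[Leading terms]\label{top}
We also need a simpler degeneration. For $U\in\SL_m^{\cE}$, define a representation on $\C^2\otimes\C^m$ by
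$$
\rho_T(x):=P_x\diag\bigl(TU_x,\,T^{-1}U_{\bar x}^{-1}\bigr)P_x^{-1}.
$$
Then $T^{-1}\rho_T(e)\to p_e\otimes U_e$, where $p_e$ has rank $1$ and $p_ep_{e'}\neq0$ unless $e'=\bar e$. So, for a cyclically reduced word $v$,
$$
T^{-|v|}\rho_T(v)\to p(v)\otimes U(v),
$$
where $p(v)$ has rank $1$ and nonzero trace.
\end{say}

\subsection*{Proof of Proposition \ref{dom}}{\ }

Let $c_n$ be the minimum of $\dim\Rel(\rho)$ on $X_n$. By Borel's theorem, for general $\rho$ every $\rho(w_j)$ has simple spectrum. So $c_n\leq sn$, and we need to prove that $c_n=s$.

Set $a:=148s$ and $b_0:=144sa^2+2$. Let $b\geq b_0$ and $\dim A\leq2a$. By Proposition \ref{control}, for a general extension $E$ of a general $B\in X_b$ by $A$,
$$
\Rel(E)\to\Rel(B)\qtq{is injective.}
$$
So $c_b$ is non-increasing for $b\geq b_0$, and $c_{b+2a}=c_b$ for some $b$ between $b_0$ and $n_1(s):=b_0(1+2as)$. It is enough to show that $c_b=s$ for this $b$. Fix $B\in X_b$ generic over $\bar\Q$, and fix $C^B\in\Rel(B)$.

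\begin{say}[Relations are functions of the eigenvalues]\label{univ}
Let $A^*\in X_{2a}$ be disjoint from $B$. Let $E$ be an extension of $B$ by $A^*$ for which $\Rel(E)\to\Rel(B)$ is injective. Since $c_{b+2a}=c_b$, this map is bijective, so $C^B$ extends to a relation $C$ of $E$.

Moreover $\Phi$ has maximal, hence locally constant, rank at $(E,1)$. So the image of its differential is locally constant along the fiber. It follows that $\Rel(E)$ is stable under conjugation by tuples $(g_j)$ near $1$ such that $g_j$ commutes with $E(w_j)$. If the $g_j$ are scalar on the $B$-part, then $gCg^{-1}=C$ by injectivity. Thus $C_j$ commutes with the centralizer of $A^*(w_j)$. That is,
$$
C_j^{A^*}\qtq{is a polynomial in} A^*(w_j).
\eqno{(\ref{univ}.1)}
$$

Take $A^*=A\oplus A'$ with $A,A'\in X_a$ and extension data $u,u'$. Passing to the quotient by $A'$, we see that $C^B$ extends to a general extension $(A,u)$. The extension is unique, so $C^A$ is a rational function of $(A,u)$. Let $r_j(A,u,\lambda)$ be the value of $C^A_j$ on the $\lambda$-eigenline of $A(w_j)$.

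Suppose that $A,A'$ are defined over $\bar\Q$ and that $\lambda$ is an eigenvalue of both $A(w_j)$ and $A'(w_j)$. Then (\ref{univ}.1) applies for general $u,u'$, and gives $r_j(A,u,\lambda)=r_j(A',u',\lambda)$. Such pairs are Zariski dense among all pairs with a common eigenvalue. Also, no eigenvalue is constant, by Borel's theorem. So $r_j=R_j(\lambda)$ for a rational function $R_j$. Since $C^A$ is a relation,
$$
\textstyle\sum_j\tr\bigl(R_j(w_j)\,w_j^{-1}dw_j\bigr)=0\qtq{on} X_a.
\eqno{(\ref{univ}.2)}
$$
\end{say}

\begin{say}[The $R_j$ are constant]
Assume that $R_1$ has a pole at $\lambda_0\in\C^*$. The function $\tr w_1$ on $X_2$ is not constant. It is therefore surjective, since $X_2$ has no nonconstant units. Choose $A_0\in X_2$ such that $\lambda_0$ is an eigenvalue of $A_0(w_1)$.

Let $E_0$ be a general extension of a general $B_0\in X_{a-2}$ by $A_0$. The eigenvalues of the $B_0(w_j)$ avoid the poles of the $R_j$. For $\rho$ near $E_0$, split off holomorphically the $2\times2$ block $\alpha_j$ of $\rho(w_j)$ that deforms $A_0(w_j)$. Proposition \ref{control}, with $c\le 4s$, says that $(\rho,g)\mapsto(g_j\alpha_jg_j^{-1})$ is a submersion to $\GL_2^s$. So (\ref{univ}.2) implies that the form $\sum_j\tr(R_j(\alpha_j)\alpha_j^{-1}d\alpha_j)$ on $\GL_2^s$ is holomorphic near $(A_0(w_j))_j$. But it has a pole where $\alpha_1$ has eigenvalue $\lambda_0$.

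Thus the $R_j$ are Laurent polynomials. If they are not all constant then, by (\ref{univ}.2), a nontrivial linear combination of the $\tr w_j^i$ with $i\neq0$ is constant on $X_a$. Let $d$ be the largest $|i|L_j$ that occurs. By (\ref{top}) we get a linear relation on $\SL_{74s}^{\cE}$ among the traces of at most $2s$ words of length $d$, no two of which are rotations of each other. Restrict to $U_e=U'_e\oplus(\det U'_e)^{-1}$ and take the part of degree $d$ in $U'$. This contradicts Lemma \ref{deck}.

After subtracting scalars from $C^B$, we may thus assume that $R_j=0$. Then $(0,C^B)$ is a relation of a general extension of $B$ by a general $A\in X_a$. Apply the last part of Proposition \ref{control} to $B$ and the span of $C^B$. It gives $C^B=0$. \qed
\end{say}

\subsection*{A test curve}{\ }

We fix constants that depend only on $s$:
$$
\begin{array}{c}
m:=n_1(2s),\qquad b:=576sm^2+2,\qquad \alpha:=4s(s+1)^2m^2,\\[1ex]
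\beta:=s^2(2b+2m)(b+4m)^2,\qquad K:=2\beta(2\alpha)^s,\\[1ex]
n_0(s):=2b+2m(2Ks^2+1).
\end{array}
$$
Let $n\geq n_0(s)$. Write $\C^n$ as a direct sum of $M>2Ks^2$ {\it moving} blocks $V_0,\dots,V_{M-1}$ of dimension $2m$, and two {\it fixed} blocks of dimensions $b$ and $b'$, where $b\leq b'<b+2m$. Let $X'\subset X_n$ be the product of the representation varieties of the blocks.

\begin{lem}\label{div}
Let $D$ be either $X'$ or a prime divisor in $X'$ whose equation involves a moving block. Then a generic point of $D$ lies in the closure of the conjugation orbit of a regular representation.
\end{lem}

Proof. Generic blocks are regular, by the proof of Proposition \ref{dom}. Let $\Sigma$ be the set of blocks that the equation involves. If $D=X'$ or $|\Sigma|\geq3$, then $D$ dominates the product of any two factors. Apply Corollary \ref{star} with $B$ a fixed block.

If $|\Sigma|\leq2$, let $B$ be a fixed block outside $\Sigma$, and treat the sum of the blocks in $\Sigma$ as a single $A_i$. We need that $\dim\Rel(A_i)\leq16sm^2$. This is clear if $\Sigma$ contains only moving blocks. Otherwise each of its two blocks is generic, hence regular with simple spectra. The diagonal parts of a relation are then scalar. The two off-diagonal parts of each $C_j$ lie in spaces of dimension $\leq2m$. \qed

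\begin{say}[The curve]\label{curve}
Let $\mathcal P\subset\SL_n$ be the group of matrices whose diagonal blocks have determinant $1$, and whose other nonzero blocks lie in the column of $V_0$. Let $D_T$ be $\diag(T1_m,T^{-1}1_m)$ on each moving block and the identity on the fixed blocks. For $(g_x,h_x)\in\mathcal P^{2r}$ generic over $\bar\Q$, set
$$
\rho_T(x):=g_xD_Th_x.
$$
For a set $I$ of blocks that contains $V_0$, or consists of a single block, the corresponding submatrices give a subquotient $\rho^I_T$.

By (\ref{top}), each moving block contributes $m$ {\it large} eigenvalues of $\rho_T(w_j)$, of order $T^{L_j}$, and $m$ {\it small} ones, of order $T^{-L_j}$. By genericity all $n$ eigenvalues have distinct leading terms, so they lie in $\C((1/T))$.

Let $\cO:=\C[[1/T]]$. We view $\xi\in\cO\otimes\lsl_n^r$ as the tangent vector $\dot\rho(x)=\xi_x\rho_T(x)$. With $k:=Mm$, the function $\sigma_i(w_j)$ and its derivatives along $\lsl_n^r$ are Laurent polynomials in $T$, whose exponents are bounded in absolute value by
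$$
d_{ij}:=L_j\min\{i,k,n-i\}.
$$
We call $T^{-d_{ij}}d\sigma_i(w_j)$ and $T^{-|i|L_j}d\tr w_j^i$ the {\it normalized differentials.} They take values in $\cO$.

For fixed $j$, the normalized $d\sigma_i(w_j)$ are $\cO$-linear coordinates on the lattice of vectors $(\dot\lambda/\lambda)_\lambda\in\cO^n$ with sum $0$. Indeed, the transition matrix has entries in $\cO$, and its determinant is the unit $\pm T^{-\sum_i d_{ij}}\prod(\lambda-\lambda')$. So the first $t$ words give a map
$$
\mathcal J_t:\cO\otimes\lsl_n^r\to\Lambda_t\cong\cO^{t(n-1)},
$$
which we may describe in either way. All this applies to the $\rho^I_T$ as well. A tangent vector of $\rho_T^I$, extended by zeros, is a tangent vector of $\rho_T$ that does not move the eigenvalues of the other blocks.

Call a vector in $\Lambda_t/T^{-1}\Lambda_t$ {\it balanced} if, for each word, it is supported on the large and small eigenvalues and has sum $0$ on each of these two sets.
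\medskip

{\it Claim \ref{curve}.1.} Let $I$ be a moving block, or consist of $V_0$ and one other moving block. Let $V_{\pm}$ be the eigenspaces of $D_T$ on $I$. Then, modulo $1/T$, the vectors $(g_x\xi_xg_x^{-1})$ with $\xi_x\in\lsl(V_+)\oplus\lsl(V_-)$ are mapped by $\mathcal J_s$ onto the space of balanced vectors of $\rho_T^I$.
\medskip

Proof. These directions do not change the top exterior powers of the limits of $T^{-1}\rho^I_T(e)$. So their images are balanced.

Surjectivity can be checked after specializing $(g,h)$ to the family (\ref{top}). There $U$ is a representation of the free group on $\cE$. It is a general one of dimension $m$, or a general extension of two such. The $2s$ positive words $w_j^{\pm1}$ are unrelated in that free group. So $U$ is regular for them, by Proposition \ref{dom} and Corollary \ref{star}, and it has simple spectra. \qed
\medskip

Adding over the pairs, we see that the reduction of $\mathcal J_t$ attains all balanced vectors, for every $I$ that contains $V_0$.
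\end{say}

Order the words so that $L_1\leq\cdots\leq L_s$.

\begin{lem}\label{short}
The cokernel of $\mathcal J_t$ has length at most $\beta L_t$.
\end{lem}

Proof. The balanced vectors have codimension $t(b+b'+1)$. So the cokernel is generated by $s(2b+2m)$ elements.

Let $I$ consist of $V_0$ and any other block, with total dimension $n'\leq b+4m$. For generic $T$, the representation $\rho^I_T$ is regular by Corollary \ref{star}, and has simple spectra. So its matrix $\mathcal J_t$ has a nonzero maximal minor. This is a polynomial in $1/T$ of degree $\leq sn'^2L_t$. The lattices of these pairs span $\Lambda_t$. Hence the cokernel is killed by $T^{-s(b+4m)^2L_t}$. \qed
\medskip

Call $t$ a {\it break} if $t\in\{0,s\}$ or $L_{t+1}>2\alpha L_t$. At a break, some traces of the longer words can be controlled at no extra cost.

\begin{lem}\label{long}
Let $0<t<s$ be a break. Then the normalized $d\tr w_j^i$, for $j>t$ and $0<|i|\leq K$, map $\ker\mathcal J_t$ onto $\cO^{2K(s-t)}$.
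\end{lem}

Proof. Let $G$ be a nontrivial combination of these differentials, with coefficients $\gamma_{ij}$ in a finitely generated field $k_0\subset \C$ that contains the parameters of $V_0$. Let $I$ consist of $V_0$ and $t+1$ other moving blocks, whose parameters are generic over $k_0$. We claim that $G$ is nonzero modulo $1/T$ on some tangent vector of $\rho_T^I$ that lies in $\ker\mathcal J_t$.

Granting this, use such sets $I$ one after the other, disjoint apart from $V_0$, and enlarge $k_0$ at each step. After at most $2Ks$ steps, no $G$ vanishes modulo $1/T$ on all the vectors obtained. We have enough blocks since $M>2Ks^2$. The lemma then follows from Nakayama's lemma.

To prove the claim, number the blocks of $I$ other than $V_0$ by $l=1,\dots,t+1$. Say $\gamma_{ij}\neq0$ for some $i>0$; the other case is symmetric. By (\ref{curve}.1), the leading coefficients of two large eigenvalues of $w_j$ on block $l$ are algebraically independent over $k_0$. So $\sum_{i>0}i\gamma_{ij}x^i$ takes different values on them. Thus (\ref{curve}.1) gives a constant vector $\xi_l$ in block $l$ such that, modulo $1/T$,
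$$
\mathcal J_t\xi_l=0\qtq{and}G(\xi_l)\neq0.
$$
Let $R$ be the rank of $\Lambda_t$ for $\rho_T^I$. The balanced vectors have codimension $t$. So there are constant vectors $\eta_1,\dots,\eta_{R-t}$ whose images are independent modulo $1/T$.

Now replace $T$ by $c_lT$ on block $l$ of $D_T$, where the $c_l$ are new variables. This only rescales the leading terms of the eigenvalues of that block. So, modulo $1/T$, we still have $\mathcal J_t\xi_l=0$, and $G(\xi_l)$ becomes a nonzero polynomial $G_l(c_l)$ all of whose exponents are $\geq L_{t+1}$.

The images of the $R+1$ vectors $\xi_l,\eta_i$ satisfy a nontrivial linear relation whose coefficients are minors. These are Laurent polynomials in $T$ and the $c_l$, and the exponents of each $c_l$ are bounded in absolute value by $\alpha L_t$. Normalize the relation by a power of $T$ and reduce modulo $1/T$. The coefficients of the $\eta_i$ must vanish. So we get a vector in $\ker\mathcal J_t$ with reduction $\sum q_l(c)\xi_l$, where not all the $q_l$ are $0$.

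The reduction of $G$ on this vector is $\sum q_l(c)G_l(c_l)$. Since $L_{t+1}>2\alpha L_t$, every exponent of $c_l$ in the $l$th term exceeds $\alpha L_t$, while none does in the other terms. So the sum is nonzero.

Finally, the $c_l$ can be absorbed into the $g_x$. For generic $c$ the new parameters are again generic over $k_0$, so they are conjugate to the original ones under $\operatorname{Aut}(\C/k_0)$. This proves the claim. \qed

\subsection*{Proof of Theorem \ref{main}}{\ }

For $0\leq t\leq s$, let $y^{(t)}$ be the following collection of functions on $X_n$:
$$
\sigma_i(w_j)\ \ (j\leq t,\ 0<i<n)\qtq{and}\tr w_j^i\ \ (j>t,\ 0<|i|\leq K).
$$
By Newton's identities, the second set generates the same ring as the $\sigma_i(w_j)$ with $j>t$ and $\min\{i,n-i\}\leq K$. So $y^{(t)}$ is part of a coordinate system on $\A^{s(n-1)}$. It is algebraically independent by Proposition \ref{dom}.

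Let $\mathcal K_t$ be the algebraic closure of $\C(y^{(t)})$ in $\C(X_n)$. We prove that $\mathcal K_t=\C(y^{(t)})$ for every break $t$, by induction. For $t=s$ this is the theorem.

\begin{say}[The case $t=0$]
We use the fact that convolution makes fibers irreducible, as in \cite{LST}. Write $n=n'+n''$ with $|n'-n''|\leq1$. On $X_{n'}\times X_{n''}\subset X_n$ we have $y^{(0)}=y'+y''$, where $y',y''$ are dominant maps to $\A^{2Ks}$.

Let $Z',Z''$ be the Galois closures of their Stein factorizations. For general $y$, the branch divisor of $Z'$ has no component in common with that of the pull-back of $Z''$ by $z\mapsto y-z$. A common subcover is then unramified in codimension $1$, hence trivial. So the two covers are linearly disjoint, and the general fiber of $y'+y''$ is irreducible.

Let $\phi\in\mathcal K_0$ be integral over $\C[y^{(0)}]$. It is regular on $X_n$, and we have shown that its restriction to $X_{n'}\times X_{n''}$ lies in $\C(y^{(0)})$. So the minimal polynomial of $\phi$ has a root in $\C(y^{(0)})$, and is linear.
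\end{say}

\begin{say}[Ramification]\label{ram}
Let $t>0$ be a break and $y:=y^{(t)}$. Let $Z$ be the normalization of $\operatorname{Spec}\C[y]$ in $\mathcal K_t$, with the induced morphism $\tilde f:X_n\to Z$. Let $\mathcal R\subset X_n$ be the preimage of the locus where $Z\to\operatorname{Spec}\C[y]$ is not \'etale. Note that $\tilde f$ is locally constant on the fibers of $f$.

If $f$ is smooth at $\rho$, then the cover has a local analytic section through $\tilde f(\rho)$. Since $Z$ is normal, $\rho\notin\mathcal R$. If $\rho$ is only regular, then its fiber contains smooth points of $f$ arbitrarily near $\rho$. This holds because matrices with a cyclic vector are dense among those with a given characteristic polynomial. So again $\rho\notin\mathcal R$, and the same holds for the closure of its orbit.

The ring $\C[X_n]$ is factorial and has only constant units. Let $h$ be a regular function whose zero set is contained in $\mathcal R$. Its prime factors define components of $\mathcal R$. So $h$ is conjugation invariant and, up to a scalar, defined over $\bar\Q$. By Lemma \ref{div}, $h|_{X'}$ is nonzero and does not involve the moving blocks. Hence
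$$
h(\rho_T)\qtq{is a nonzero constant.}
\eqno{(\ref{ram}.1)}
$$
\end{say}

\begin{say}[Counting degrees]\label{elim}
For $\phi\in\C(X_n)$, let $\deg\phi$ be the degree in $T$ of $\phi\bigl((g_xD_Th_x)_x\bigr)$, where now $g_x,h_x$ are general in $\SL_n$. It is additive on products, and invariant vector fields do not increase it. For regular $\phi\neq0$ we have $\deg\phi\geq\deg_T\phi(\rho_T)$. We also have $\deg\phi\geq0$, since $D_T$ is conjugate to $D_{1/T}$.

Let $d_i$ be the exponent used to normalize $dy_i$. Then $\deg y_i\leq d_i$. Set $\Delta:=\sum d_i$ and $\delta:=\beta L_t$. By Lemmas \ref{short} and \ref{long}, the Jacobian matrix of $y$, with respect to a basis of $\lsl_n^r$, has a maximal minor $Q$ such that
$$
\deg_TQ(\rho_T)\geq\Delta-\delta.
$$
Let $h$ be the product, with multiplicities, of the prime factors of $Q$ whose zero sets lie in $\mathcal R$. By (\ref{ram}.1), $\deg(Q/h)\geq\Delta-\delta$. Since $\deg Q\leq\Delta$, we get
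$$
\deg h+(\Delta-\deg Q)\leq\delta\qtq{and}\deg h\leq\delta.
\eqno{(\ref{elim}.1)}
$$

The derivation $\partial:=\partial/\partial y_i$ extends uniquely to $\mathcal K_t$. By Cramer's rule, it is the restriction of $Q^{-1}\theta$, where $\theta$ is a combination of invariant vector fields with regular coefficients of degree $\leq\Delta-d_i$.

Let $\phi\in\C[Z]$. Then $\partial^N\phi$ is regular outside $\mathcal R$. If $Q$ vanishes to order $\mu\geq1$ along a divisor, then each application of $\partial$ raises the pole order there by at most $\mu+1\leq2\mu$. So $h^{2N}\partial^N\phi$ is regular on $X_n$. By (\ref{elim}.1),
$$
\deg\bigl(h^{2N}\partial^N\phi\bigr)\leq\deg\phi+N(2\deg h+\Delta-d_i-\deg Q)\leq\deg\phi+N(2\delta-d_i).
$$
If $d_i>2\delta$ then this is negative for large $N$, and so $\partial^N\phi=0$.

Let $t'$ be the previous break. For $t'<j\leq t$ we have $L_j\geq(2\alpha)^{-s}L_t$. So, for $K<i<n-K$,
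$$
d_{ij}>KL_j\geq2\beta L_t=2\delta.
$$
Thus $\phi$ is a polynomial in these $\sigma_i(w_j)$, with coefficients in $\mathcal K_t$ that are killed by all the corresponding derivations. Such coefficients are algebraic over the remaining coordinates, so they lie in $\mathcal K_{t'}=\C(y^{(t')})$. Hence $\phi\in\C(y)$. This completes the induction and the proof of Theorem \ref{main}. \qed
\end{say}

\subsection*{Other fields}{\ }

The spectral map is defined over $\Z$. So Theorem \ref{main} holds over every field of characteristic $0$ and, for given $n$ and given words, in all sufficiently large characteristics.

The proof says nothing about a fixed small characteristic. Lemmas \ref{deck} and \ref{irr} use the action of $\operatorname{Gal}(\bar\Q/\Q)$ on roots of unity, and Paragraph \ref{elim} uses Taylor's formula.

Even over $\C$, there is a large gap between our $n_0(s)$ and the linear lower bound of (\ref{ex}.3). I do not know whether a linear bound suffices.

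\begin{thebibliography}{BGGT12}

\bibitem[BK13]{BK}
T.~Bandman and B.~Kunyavski\u{\i}, \emph{Criteria for equidistribution of solutions of word equations on $SL(2)$}, J. Algebra \textbf{382} (2013), 282--302.

\bibitem[Bor83]{Bor}
A.~Borel, \emph{On free subgroups of semi-simple groups}, Enseign. Math. (2) \textbf{29} (1983), 151--164.

\bibitem[BGGT12]{BGGT}
E.~Breuillard, B.~Green, R.~Guralnick, and T.~Tao, \emph{Strongly dense free subgroups of semisimple algebraic groups}, Israel J. Math. \textbf{192} (2012), 347--379.

\bibitem[GM95]{GM}
F.~A. Gr\"unbaum and C.~C. Moore, \emph{The use of higher-order invariants in the determination of generalized Patterson cyclotomic sets}, Acta Cryst. Sect. A \textbf{51} (1995), 310--323.

\bibitem[Hor72]{Hor}
R.~D. Horowitz, \emph{Characters of free groups represented in the two-dimensional special linear group}, Comm. Pure Appl. Math. \textbf{25} (1972), 635--649.

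\bibitem[Kol14]{Kol}
J.~Koll\'ar, \emph{The Lefschetz property for families of curves}, arXiv:1403.2670, 2014.

\bibitem[LST19]{LST}
M.~Larsen, A.~Shalev, and P.~H. Tiep, \emph{The probabilistic Waring problem for finite simple groups}, Ann. of Math. (2) \textbf{190} (2019), 561--608.

\bibitem[LLM17]{LLM}
S.~Lawton, L.~Louder, and D.~B. McReynolds, \emph{Decision problems, complexity, traces, and representations}, Groups Geom. Dyn. \textbf{11} (2017), 165--188.

\bibitem[M\'SS07]{MSS}
J.~A. Mingo, P.~\'Sniady, and R.~Speicher, \emph{Second order freeness and fluctuations of random matrices. II. Unitary random matrices}, Adv. Math. \textbf{209} (2007), 212--240.

\bibitem[Peb04]{Peb}
L.~Pebody, \emph{The reconstructibility of finite abelian groups}, Combin. Probab. Comput. \textbf{13} (2004), 867--892.

\end{thebibliography}

\end{document}
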